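# Storing and sampling a permutation take Θ(log n / log log n) cell probes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a permutation $\pi$ of $[n]$ is stored in $\log n!+r$ bits, with cells of $\Theta(\log n)$ bits. We show that evaluating $\pi(i)$ with $t\le(1-\varepsilon)\log n/\log\log n$ adaptive probes forces $r=\Omega_\varepsilon(n/t)$. We also show that $O(\log n/\log\log n)$ probes suffice with $r=O(\log n)$. The same arguments show that sampling a nearly uniform permutation takes $\Theta(\log n/\log\log n)$ probes per output. This answers two questions of Alekseev, Göös, Myasnikov, Riazanov and Sokolov (STOC 2026), whose lower bound was $(\log n)^{1/2-\varepsilon}$. Our lower bound adapts the information accounting that Liu introduced for range minimum queries.

## 1. Introduction

Logarithms are to base 2. A *memory* is an element of $\Omega=\Sigma_1\times\dots\times\Sigma_s$, where $|\Sigma_j|\le 2^w$. A *forest of depth $t$* is a map $f=(f_1,\dots,f_n):\Omega\to[n]^n$ in which each $f_i$, called *query $i$*, is computed with at most $t$ adaptive probes. We study two problems.

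- **Storing.** A data structure with *redundancy* $r$ is a forest with $\log|\Omega|\le\log n!+r$ whose image contains $S_n$. Every deterministic cell-probe structure for $\pi(i)$ with worst-case time $t$ gives such a forest: on memories that encode nothing, stop after $t$ probes and output an arbitrary element of $[n]$.
- **Sampling.** The number of cells is unrestricted. The *error* of a forest is the total variation distance between $f(x)$, for uniform $x\in\Omega$, and a uniform permutation.

### Previous results

**Storing.** A plain array has constant query time and redundancy $\Theta(n)$. Munro, Raman, Raman and Rao [MRRR] support both $\pi$ and $\pi^{-1}$ with $(2+\varepsilon)\log n/\log\log n+O(1)$ probes and redundancy $O(n(\log\log n)^3/\log^2 n)$.

Golynski [Gol] showed that supporting *both* directions with $\frac1{16}\log n/\log\log n$ probes requires redundancy $\Omega(n(\log\log n)^2/\log n)$. His argument needs the inverse queries. For $\pi(i)$ alone, the best adaptive bound is due to Alekseev et al. [AGMRS]: $(\log n)^{1/2-\varepsilon}$ probes require redundancy $n^{\Omega(1)}$. They raise the question of whether dropping inverse queries permits better structures.

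**Sampling.** Viola [Vio] conjectured that sampling needs $\omega(1)$ probes. He and Yu and Zhan [YZ] proved nonadaptive lower bounds. Alekseev et al. proved the adaptive lower bound $(\log n)^{1/2-\varepsilon}$. Their Question 1 asks for the least depth that achieves error 1% with cell alphabet $[n]$.

The upper bound they cite is Czumaj's $O(\log^2n)$ [Czu]. The Thorp shuffle has since been shown to mix in $O(\log n)$ rounds (see the account in [Mon]). When $n$ is a power of two, packing consecutive rounds into cells turns this into an $O(\log n/\log\log n)$-probe sampler.

### New results

**Theorem 1 (lower bound).** Fix $0<\varepsilon<1$ and let $n$ be sufficiently large. Let $w,t\ge1$ be integers with
$$t\le(1-\varepsilon)\frac{\log n}{\log w+6},\qquad\text{and put}\qquad \rho=\frac{\varepsilon^2\,n\log n}{140\,t(t+w)}.$$

- (a) Every data structure answering $\pi(i)$ with $t$ probes has redundancy greater than $\rho$.
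- (b) Every sampler of depth $t$ has error at least $1-2^{1-\rho}$.

For $w=\Theta(\log n)$, we have $\rho=\Omega_\varepsilon(n/t)$.

**Theorem 2 (upper bound).** Let $w\ge\log n$.

- (a) Every permutation can be stored in $\log n!+O(\log n)$ bits so that $\pi(i)$ and $\pi^{-1}(i)$ each take $O(1+\log n/\log w)$ probes.
- (b) For every cell alphabet $\Sigma$ with $\lceil\log|\Sigma|\rceil=w$, there is a sampler of depth $O(1+\log n/\log w)$ and error $O(n^{-1/2})$.

Theorem 1 and Theorem 2(a) are the main results. Theorem 2(b) is a by-product that covers every $n$ and does not rely on the Thorp shuffle. For $w=\lceil\log n\rceil$, the theorems have the following consequences.

1. For every redundancy $r$ with $C\log n\le r\le n\log\log n/\log n$, where $C$ is an absolute constant, the optimal query time is $\Theta(\log n/\log\log n)$. This holds with or without inverse queries.
2. The optimal redundancy for constant query time is $\Theta(n)$, which the plain array attains.
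3. The answer to Question 1 of [AGMRS] is $\Theta(\log n/\log\log n)$. Even error $1-2^{-n/\log n}$ requires $(1-o(1))\log n/\log\log n$ probes.

Two limitations should be noted. Theorem 2 is a cell-probe result: its query algorithm contains input-independent tables obtained by the probabilistic method, and we give no efficient encoder. Also, when $n\log\log n/\log n\ll r\ll n$, we only show that the query time lies between $\Omega(n/r)$ and $O(\log n/\log\log n)$.

### The method

Liu's lower bound for range minimum queries [Liu] makes memory unavailable one layer at a time. It reruns the queries on the remaining cells and charges information to the certificates that are lost. Small redundancy makes each layer almost independent of the remaining memory, so the charges telescope over all layers.

We use this accounting with random layers in place of layers probed by public queries. The new ingredient is the price of a lost certificate. If changing a cell keeps the output a permutation, the change can only rearrange answers among the queries that read that cell. A decoder can therefore try every content of a missing cell and obtain a short list that usually contains the lost answer. As a result, a probe is charged about $\log w$ bits, although it reads $w$ bits. Since $nt$ probes must account for about $n\log n$ bits, we get $t\gtrsim\log n/\log w$.

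We control the cells that cannot be changed in this way by the random-order coding argument of Paturi, Pudlák and Zane [PPZ]. Encoding the answers lost by deleting cells also appears in [Gol], and treating heavily probed cells separately is standard.

## 2. The lower bound

Fix a forest $f$ of depth $t$. Call $x$ *valid* if $f(x)\in S_n$. Write $x^{j\leftarrow a}$ for $x$ with cell $j$ replaced by $a$.

Let $X$ be any random variable supported on valid memories, and put
$$\Pi=f(X),\qquad R=\log|\Omega|-H(X).$$

**Theorem 3 (accounting inequality).** For every integer $M\ge1$,
$$H(\Pi)\le nt(\log w+6)+\frac{4nt^2\lceil\log n\rceil}{M}+(M+4tw)R.$$

The number of cells does not appear. This is why the inequality applies to samplers as well as data structures.

### 2.1 Telescoping over layers

**Lemma 4.** Partition the cells into $M$ layers. Let $X_\ell$ be the contents of layer $\ell$ and $X_{-\ell}$ the contents of all other layers. Then
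$$H(\Pi)\le\sum_{\ell=1}^M H(\Pi\mid X_{-\ell})+MR.$$

*Proof.* Let $\Omega_\ell$ be the product of the alphabets in layer $\ell$. Since $H(X_{-\ell})\le\log|\Omega|-\log|\Omega_\ell|$,
$$H(X_\ell\mid X_{-\ell})\ge\log|\Omega_\ell|-R\ge H(X_\ell\mid X_{<\ell})-R.$$
Therefore
$$\begin{aligned}
H(\Pi\mid X_{<\ell})-H(\Pi\mid X_{\le\ell})
&=H(X_\ell\mid X_{<\ell})-H(X_\ell\mid X_{<\ell},\Pi)\\
&\le R+H(X_\ell\mid X_{-\ell})-H(X_\ell\mid X_{-\ell},\Pi)\\
&=R+H(\Pi\mid X_{-\ell}).
\end{aligned}$$
The last step uses that $X$ determines $\Pi$. Summed over $\ell$, the left side telescopes to $H(\Pi)$. ∎

### 2.2 Few cells are fragile

Cell $j$ is *fragile* in a valid memory $x$ if $x^{j\leftarrow a}$ is invalid for more than half of the symbols $a\in\Sigma_j$. Let $\varphi$ be the expected number of fragile cells in $X$.

**Lemma 5.** $\varphi\le4tR$.

*Proof.* Fix an ordering of the cells. Call a symbol $a$ *excluded at $j$* if, on $X^{j\leftarrow a}$, two distinct queries return the same value while probing only $j$ and earlier cells. Let $e_j$ be the fraction of $\Sigma_j$ that is excluded.

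The excluded set is determined by the earlier cells, and it never contains $X_j$. Hence
$$H(X_j\mid\text{earlier cells})\le\log|\Sigma_j|+\mathbb E\log(1-e_j)\le\log|\Sigma_j|-\mathbb E\,e_j.$$
By the chain rule, $\sum_j\mathbb E\,e_j\le R$ for every ordering.

Now choose the ordering uniformly at random. Suppose $x$ is valid and $x^{j\leftarrow a}$ is not, and fix two queries that collide on $x^{j\leftarrow a}$. They probe at most $2t$ cells. One of these is $j$, since otherwise they would collide on $x$. With probability at least $1/(2t)$, cell $j$ comes last among these cells, and then $a$ is excluded.

So if $j$ is fragile in $x$, the average of $e_j$ over orderings is at least $1/(4t)$. This gives $\varphi/(4t)\le R$. ∎

### 2.3 The information in one layer

**Lemma 6.** Let $D$ contain each cell independently with probability $1/M$, independently of $X$. Let $X_{-D}$ be the contents of the cells outside $D$. Then
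$$M\cdot\mathbb E_D\,H(\Pi\mid X_{-D})\le nt(\log w+6)+w\varphi+\frac{4nt^2\lceil\log n\rceil}{M}.$$

*Proof.* We encode $f(x)$, for a valid $x$, for a decoder who knows $D$ and $x_{-D}$.

**What the decoder computes.** It runs every query until the query finishes or first tries to probe a cell of $D$. In the second case the query *stalls* at that cell. Let $Q_j$ be the set of queries stalled at $j\in D$.

Say that $a\in\Sigma_j$ *certifies* $y\in[n]$ if some query in $Q_j$, run on $x^{j\leftarrow a}$, returns $y$ without probing $D\setminus\{j\}$. The decoder can compute the list
$$\Lambda_j=\{y:\text{at least a quarter of the symbols of }\Sigma_j\text{ certify }y\}.$$
Each symbol certifies at most $|Q_j|$ values, so $|\Lambda_j|\le4|Q_j|$.

**The message.** Call a cell *special* if it is fragile in $x$ or is probed by more than $w$ queries on $x$. At most $nt/w$ cells are of the second kind. If $j\in D$ is not special, then $|\Lambda_j|\le4w$.

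Process the cells $j\in D$ with $Q_j\ne\emptyset$ in order. For each, send one bit saying whether $j$ is special, and continue as follows.

- If $j$ is special, send $x_j$ in $w$ bits. The decoder resumes the queries in $Q_j$. For each of them that tries to probe $D\setminus\{j\}$, send its answer in full, using $\lceil\log n\rceil$ bits.
- If $j$ is not special, send for each $i\in Q_j$ one bit saying whether $f_i(x)\in\Lambda_j$. If it is, send its index in $\Lambda_j$, using $\lceil\log4w\rceil$ bits. Otherwise send the answer in full.

The decoder recovers $f(x)$ and knows where the message ends. So for every $D$, the expected message length is at least $H(\Pi\mid X_{-D})$.

**The length apart from full answers.** Fix $x$ and average over $D$. The expected number of stalled queries is at most $nt/M$. Flags and indices cost at most $\log w+5$ bits per stalled query. If $x$ has $\varphi(x)$ fragile cells, the contents of special cells cost at most $(nt+w\varphi(x))/M$ bits in expectation.

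**Full answers.** Fix one of the at most $nt$ pairs $(i,j)$ such that query $i$ probes $j$ on $x$. We claim that, conditioned on $j\in D$,
$$\Pr[\,i\text{ stalls at }j\text{ and its answer is sent in full}\,]\le4t/M.\tag{1}$$

If $j$ is special, the event requires another cell probed by $i$ to lie in $D$. This has probability at most $t/M$.

Suppose $j$ is not special. Put $y=f_i(x)$, and let $G$ be the set of symbols $a$ for which $x^{j\leftarrow a}$ is valid. Then $|G|\ge|\Sigma_j|/2$. For each $a\in G$, some query $i_a$ returns $y$ on $x^{j\leftarrow a}$, because the output is a permutation.

This run of $i_a$ probes $j$. Otherwise it would also be the run of $i_a$ on $x$. Validity of $x$ would then force $i_a=i$, whereas $i$ does probe $j$ on $x$.

Call $a\in G$ *blocked* if this run probes $D\setminus\{j\}$. If $a\in G$ is not blocked, then $i_a\in Q_j$ and $a$ certifies $y$. Hence $y\notin\Lambda_j$ implies that more than a quarter of $\Sigma_j$ is blocked. The runs do not depend on $D$, so each $a$ is blocked with probability at most $t/M$. Markov's inequality proves (1).

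Full answers therefore cost at most $nt\cdot\frac1M\cdot\frac{4t}M\cdot\lceil\log n\rceil$ bits in expectation. Adding the costs and averaging over $X$ proves the lemma. ∎

*Proof of Theorem 3.* Assign each cell independently and uniformly to one of $M$ layers. Each layer is distributed as $D$ in Lemma 6. Average Lemma 4 over the assignment, then apply Lemmas 6 and 5. ∎

### 2.4 Proof of Theorem 1

Let $p_\pi=|f^{-1}(\pi)|/|\Omega|$ and
$$P=\{\pi\in S_n:\ p_\pi\ge2^{-\rho}/n!\}.$$
We claim that $|P|<2^{-\rho}n!$.

Suppose not. Choose $\Pi$ uniformly in $P$, and then $X$ uniformly in $f^{-1}(\Pi)$. Then $H(\Pi)\ge\log n!-\rho$, and
$$H(X)=\log|P|+\mathbb E\log(p_\Pi|\Omega|)\ge\log|\Omega|-2\rho.$$
Thus $R\le2\rho$. Apply Theorem 3 with $M=\lceil32t^2/\varepsilon\rceil\le33t^2/\varepsilon$, using $\lceil\log n\rceil\le2\log n$:
$$\log n!\le(1-\varepsilon)n\log n+\frac\varepsilon4n\log n+\Big(\frac{66t^2}{\varepsilon}+8tw+1\Big)\rho.$$
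The last term is at most $67t(t+w)\rho/\varepsilon<\frac\varepsilon2n\log n$. So $\log n!<(1-\varepsilon/4)n\log n$, which is false for large $n$. This proves the claim.

For (a), a data structure with redundancy at most $\rho$ would have $P=S_n$, contradicting the claim.

For (b), one minus the error equals
$$\sum_{\pi\in S_n}\min(p_\pi,1/n!)\le\frac{|P|}{n!}+\sum_{\pi\notin P}p_\pi\le2^{1-\rho}.\qquad∎$$

## 3. The upper bound

We build a shallow network of large switches, controlled by only about $\log n!$ bits. We then show that two random settings rarely give the same permutation. Throughout, $n$ is sufficiently large.

For a partition $\lambda\vdash N$, let $V_\lambda$ be the corresponding irreducible representation of $S_N$ and $\chi_\lambda$ its character. Its dimension $d_\lambda$ is the number of standard tableaux of shape $\lambda$. We use Fourier analysis on $S_N$ in the manner of Diaconis and Shahshahani [DS], together with four known facts.

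- **(F1) Young's rule** [Sta]. The subspace of $V_\lambda$ fixed by $S_{\alpha_1}\times\dots\times S_{\alpha_u}$, where $\sum\alpha_i=N$, has dimension $K_{\lambda\alpha}$. This is the number of semistandard tableaux of shape $\lambda$ and content $\alpha$.
- **(F2) Hook-content formula** [Sta]. The number of semistandard tableaux of shape $\lambda$ with entries in $[u]$ is $\frac{d_\lambda}{N!}\prod_{(i,j)\in\lambda}(u+j-i)$.
- **(F3) Sum of inverse dimensions** [LS]. $\sum_{\lambda\vdash N}1/d_\lambda=2+O(1/N)$.
- **(F4) Expanders.** For all large $m$ there is a regular bipartite multigraph of constant degree, with $m$ vertices on each side, with the following property. If no edge joins a left set $U$ to a right set $I$, then
$$|U||I|\le10^{-4}(m-|U|)(m-|I|).$$
This is the expander mixing lemma for a graph with normalized second eigenvalue at most $1/100$ in absolute value; see [HLW].

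### 3.1 A bound on Kostka numbers

**Lemma 7.** Let $q$ exceed a sufficiently large absolute constant. Let $\alpha$ be a composition of $N$ into $u\le N/q$ parts. Then for every $\lambda\vdash N$,
$$K_{\lambda\alpha}/d_\lambda\le d_\lambda^{-\log q/(8\log N)}.$$

*Proof.* Let $k=N-\lambda_1$. The case $k=0$ is trivial.

**Case 1: $0<k\le Nq^{-1/4}$.** Let $\nu$ be $\lambda$ without its first row. A tableau of content $\alpha$ is determined by its part below the first row. That part is determined by its content and its standardization. Hence $K_{\lambda\alpha}\le\binom{u+k-1}{k}d_\nu$.

We also have $d_\lambda\ge\binom{N-k}{k}d_\nu$. To see this, start the first row with $1,\dots,k$, fill $\nu$ in a standard way with any $k$ of the other numbers, and put the rest in the first row. Therefore
$$\frac{K_{\lambda\alpha}}{d_\lambda}\le\Big(\frac{u+k}{N-2k}\Big)^k\le(4q^{-1/4})^k\le q^{-k/8}.$$
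Since $d_\lambda\le N^k$, the claim follows.

**Case 2: $k>Nq^{-1/4}$.** We may assume $\lambda$ has at most $u$ rows, since otherwise $K_{\lambda\alpha}=0$. Number the boxes $b=1,\dots,N$ row by row, and let $j_b$ be the column of box $b$. Put $z=\lceil N/\sqrt q\rceil\ge u\sqrt q$. Then
$$\frac{u+j_b}{b}\le\Big(1+\frac zb\Big)\max\Big(\frac{j_b}b,\frac1{\sqrt q}\Big).$$
So (F2) gives
$$\frac{K_{\lambda\alpha}}{d_\lambda}\le\prod_b\frac{u+j_b}{b}\le\binom{N+z}{z}\Psi^{-1},\qquad\text{where }\Psi=\prod_b\min\Big(\frac b{j_b},\sqrt q\Big).$$

Every factor of $\Psi$ is at least 1, and boxes below the first row have $b\ge2j_b$. Thus $\Psi\ge2^k$. For large $q$,
$$\log\binom{N+z}z=O\Big(\frac{N\log q}{\sqrt q}\Big)\le k/2.$$
It follows that $K_{\lambda\alpha}/d_\lambda\le\Psi^{-1/2}$.

Finally, put $\theta=\log q/(2\log N)\le1/2$. For $1\le x\le N$ we have $\min(x,\sqrt q)\ge x^\theta$. Hence $\Psi\ge(N!/\prod_i\lambda_i!)^\theta\ge d_\lambda^\theta$, which finishes the proof. ∎

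### 3.2 Return probabilities

We may assume $w\le n^{0.1}$. For larger $w$, the construction for word size $\lfloor n^{0.1}\rfloor$ already uses $O(1)$ probes. Set
$$q=\Big\lceil\frac{200w}{\log w}\Big\rceil,\qquad T=\Big\lceil\frac{24\log n}{\log q}\Big\rceil,\qquad m=\lfloor n/q\rfloor,\qquad Y=n^{q/T}.$$
Then $24\le T\le\log n$ and $T=O(\log n/\log w)$. Also $\log Y\le q\log q/24=O(w)$. Since $q\log q\ge180\log n$ and $T\le25\log n/\log q$, we have $q\ge6T$, so $Y\ge n^6$.

Partition $[n]$ into $m$ *blocks* with sizes in $[q,2q)$. For a set $J$ of blocks, define
$$H_J=\prod_{B\in J}\mathrm{Sym}(B),\qquad a_J(\lambda)=\frac{\dim V_\lambda^{H_J}}{d_\lambda},\qquad Z(J)=\sum_{\lambda\vdash n}d_\lambda^2\,a_J(\lambda)^T,$$
where $V_\lambda^{H_J}$ is the subspace fixed by $H_J$.

Let $\mathcal D_J$ be the law of $\sigma h\sigma^{-1}$, for independent uniform $\sigma\in S_n$ and $h\in H_J$. By Schur's lemma, the average of $g\sim\mathcal D_J$ acts on $V_\lambda$ as the scalar $a_J(\lambda)$. Thus, for every $\pi$,
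$$\mathbb E_{g\sim\mathcal D_J}\,\chi_\lambda(g\pi)=a_J(\lambda)\chi_\lambda(\pi).\tag{2}$$
Recall also that
$$n!\cdot\mathbf 1[\pi=\mathrm{id}]=\sum_\lambda d_\lambda\chi_\lambda(\pi).\tag{3}$$
So $Z(J)/n!$ is the probability that a product of $T$ independent samples from $\mathcal D_J$ is the identity.

**Lemma 8.** Suppose the blocks of $J$ contain $k$ points in total.

- (a) If $k=n$, then $Z(J)\le1+O(1/n)$.
- (b) $Z(J)\le3n^{3(n-k)}$.
- (c) $Z(J)\le n!\,n^{-k/4}$.

*Proof.* If $k=0$, then $Z(J)=n!$ and the claims hold. Otherwise, regard $H_J$ as a subgroup of the symmetric group $S_k$ on these $k$ points, and define $a_J(\mu)$ for $\mu\vdash k$ in the same way. By (F1), Lemma 7 and the choice of $T$,
$$a_J(\mu)^T\le d_\mu^{-3}.\tag{4}$$

**(a)** The trivial representation contributes 1 and the sign representation contributes 0. By (4) and (F3), all others together contribute $O(1/n)$.

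**(b)** Let $c_{\lambda\mu}$ be the multiplicity of $V_\mu$ in the restriction of $V_\lambda$ to $S_k$. Then $a_J(\lambda)$ is the average of the $a_J(\mu)$ with weights $c_{\lambda\mu}d_\mu/d_\lambda$. By convexity and (4),
$$a_J(\lambda)^T\le\sum_\mu\frac{c_{\lambda\mu}d_\mu}{d_\lambda}\,d_\mu^{-3}.\tag{5}$$
Frobenius reciprocity gives
$$\sum_\lambda c_{\lambda\mu}d_\lambda=\frac{n!}{k!}\,d_\mu.\tag{6}$$
In particular, $d_\mu\ge d_\lambda/n^{n-k}$ whenever $c_{\lambda\mu}>0$. So (5) gives $a_J(\lambda)^T\le n^{3(n-k)}d_\lambda^{-3}$, and (F3) proves (b).

**(c)** First suppose $k\ge\sqrt n$. By (5), (6) and (F3),
$$Z(J)\le\frac{n!}{k!}\sum_{\mu\vdash k}\frac1{d_\mu}\le\frac{3\,n!}{k!}\le n!\,n^{-k/4}.$$

Now suppose $k<\sqrt n$. We bound the probability that $T$ samples from $\mathcal D_J$ multiply to the identity. The samples act on $T$ independent uniform $k$-subsets of $[n]$.

Expose the $kT$ points of these subsets one at a time. Each repeats an earlier point with conditional probability at most $kT/(n-k)\le n^{-1/3}$. So the probability of at least $kT/4$ repeats is at most $2^{kT}n^{-kT/12}\le n^{-k}$.

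If there are fewer repeats, more than $kT/2$ points lie in exactly one subset. For the product to be the identity, each such point must be fixed by the one sample that acts on it. A uniform permutation of $q'\ge q$ points fixes $j$ given points with probability
$$(q'-j)!/q'!\le(q'!)^{-j/q'}\le(e/q)^j.$$
Conditioned on the conjugating permutations, all these points are therefore fixed with probability at most $(e/q)^{kT/2}\le q^{-kT/4}\le n^{-6k}$. Finally, $n^{-k}+n^{-6k}\le n^{-k/4}$. ∎

### 3.3 The network

Let $L$ be an integer with
$$\frac{\log n!}T\le L\le\frac{\log n!}T+3\log n.$$
The memory $x$ consists of $T$ strings of $L$ bits, one for each *stage*. Split each string as evenly as possible into $m$ *fields*. Since $L/m=(1+o(1))\log Y$, each field has between $0.8\log Y$ and $2\log Y$ bits, so it can be read with $O(1)$ probes. Join the $m$ fields to the $m$ blocks by the graph in (F4).

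For each stage $\ell$, make the following independent uniform choices, which will later be fixed:

- a permutation $\sigma_\ell\in S_n$;
- for each block $B$, a table mapping the contents of the stage-$\ell$ fields adjacent to $B$ to an element of $\mathrm{Sym}(B)$.

Let $h_\ell(x)$ act on each block as its table prescribes. Define
$$g_\ell(x)=\sigma_\ell h_\ell(x)\sigma_\ell^{-1},\qquad F(x)=g_T(x)\cdots g_1(x).$$

To apply $g_\ell(x)$ or its inverse to a point $i$, it suffices to read the fields adjacent to the block containing $\sigma_\ell^{-1}(i)$. So $F(x)$ and its inverse can be evaluated at any point with $O(T)$ probes.

**Lemma 9.** The choices can be fixed so that, for independent uniform memories $x,x'$,
$$n!\,\Pr[F(x)=F(x')]\le\Big(1+(n!)^{1/T}2^{-L}+O\big(\tfrac1{nT}\big)\Big)^T.$$

*Proof.* We bound the average over all choices. First fix $x$ and $x'$. Let $U_\ell$ be the set of stage-$\ell$ fields on which they differ, and let $J(U_\ell)$ be the set of adjacent blocks. Then $g_\ell(x')^{-1}g_\ell(x)$ has law $\mathcal D_{J(U_\ell)}$ and is independent of the other stages.

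Put $\Delta_0=\mathrm{id}$ and $\Delta_\ell=g_\ell(x)\Delta_{\ell-1}g_\ell(x')^{-1}$, so that $\Delta_T=F(x)F(x')^{-1}$. Characters are invariant under conjugation, so (2) gives
$$\mathbb E\chi_\lambda(\Delta_\ell)=a_{J(U_\ell)}(\lambda)\,\mathbb E\chi_\lambda(\Delta_{\ell-1}).$$
By (3) and Hölder's inequality,
$$n!\,\Pr[F(x)=F(x')]=\sum_\lambda d_\lambda^2\prod_\ell a_{J(U_\ell)}(\lambda)\le\prod_\ell Z(J(U_\ell))^{1/T}.$$

Now average over $x$ and $x'$. The sets $U_\ell$ are independent and identically distributed, so the bound becomes $W^T$, where
$$W=\sum_{U\subseteq[m]}\Pr[U_1=U]\;Z(J(U))^{1/T}.$$
Write $u=|U|$ and $v=m-u$. Let $I$ be the set of blocks outside $J(U)$, and let $k$ be the number of points in the blocks of $J(U)$. By (F4),
$$u|I|\le10^{-4}\,v\,|J(U)|.\tag{7}$$
We split the sum into four ranges.

**Range $u=0$.** This term equals $2^{-L}(n!)^{1/T}$.

**Range $u=m$.** By Lemma 8(a), this term is at most $1+O(1/(nT))$.

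**Range $m/100\le u<m$.** By (7), $|I|\le v/100$, so $n-k\le qv/50$. Lemma 8(b) gives $Z^{1/T}\le3Y^{0.06v}$. The $v$ fields outside $U$ agree with probability at most $Y^{-0.8v}$, and there are at most $n^v$ such sets $U$. This range contributes at most
$$\sum_{v\ge1}3(nY^{-0.7})^v=O(n^{-3}).$$

**Range $1\le u<m/100$.** Here $|J(U)|\ge50u$. This is immediate if $|I|\le m/2$, and it follows from (7) otherwise. So $k\ge50qu$, and Lemma 8(c) gives $Z^{1/T}\le(n!)^{1/T}Y^{-12u}$. The fields outside $U$ agree with probability at most $2^{-L}Y^{2u}\le(n!)^{-1/T}Y^{2u}$. This range contributes at most
$$\sum_{u\ge1}(nY^{-10})^u=O(n^{-3}).$$

Adding the four ranges proves the lemma. ∎

### 3.4 Proof of Theorem 2

**(a)** Take $L=\lceil(\log n!)/T\rceil$. By Lemma 9, the collision probability of $F$ is at most $3^T/n!$. So the image $A$ of $F$ has size at least $3^{-T}n!$.

Choose $3^Tn^2$ independent uniform permutations $\tau_c$. A given $\pi$ lies in none of the sets $\tau_cA$ with probability at most $e^{-n^2}<1/n!$. We can therefore fix the $\tau_c$ so that these sets cover $S_n$.

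Store $\pi$ as a pair $(c,x)$ with $\pi=\tau_cF(x)$. This takes
$$TL+\lceil\log(3^Tn^2)\rceil=\log n!+O(\log n)$$
bits. A query in either direction reads $c$ with $O(1)$ probes and evaluates the network with $O(T)$ probes.

**(b)** Take $L=\lceil(\log n!)/T+2\log n\rceil$. Lemma 9 gives collision probability at most $(1+O(1/n))/n!$. By Cauchy–Schwarz, $F(x)$ is within total variation distance $O(n^{-1/2})$ of uniform.

Each field has $O(w)$ bits. It can be generated from $O(1)$ cells of its own, by reduction modulo a power of two, with error at most $n^{-3}$. There are $mT\le n$ fields, so this adds at most $n^{-2}$ to the error. ∎
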